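# Rigidity of convex surfaces in anti-de Sitter space, and Mess's conjecture on induced metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two metrics of curvature $\le -1$, in the sense of Alexandrov, on a closed surface of genus at least 2 are induced on the boundary of a unique convex domain in a unique globally hyperbolic maximal anti-de Sitter 3-manifold. No regularity is assumed. The case of two hyperbolic metrics is Mess's conjecture that such a manifold is determined by the metric on the boundary of its convex core. The rigidity theorem needs no group action, and shows that an anti-de Sitter quasicircle is determined by the gluing map of its convex hull. The same method proves that every compact hyperbolic 3-manifold with convex boundary is determined by its boundary metric.

## 1. Introduction

Alexandrov proved that every metric of nonnegative curvature on the sphere is induced on the boundary of a convex body. Pogorelov [Po] proved that the body is unique. We prove the analogue of both theorems for anti-de Sitter (AdS) spacetimes.

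Let $S$ be a closed oriented surface of genus at least 2, with Teichmüller space $\mathcal T$. Mess [Me] showed that globally hyperbolic maximal (GHM) AdS structures on $S\times\mathbb R$ are parametrized by their left and right holonomies $(\rho_l,\rho_r)\in\mathcal T\times\mathcal T$. The two boundary components of the convex core carry hyperbolic metrics $m_\pm$. Mess conjectured that each pair $(m_+,m_-)$ occurs exactly once. More generally, one asks for a spacetime containing a past-convex and a future-convex Cauchy surface with prescribed metrics $d_+$ and $d_-$ [B+].

### Previous results

* **Smooth metrics of curvature $<-1$.** Existence is due to Tamburelli [Ta] and uniqueness among smooth realizations to Prosanov–Schlenker–Smith [PSS]. The latter paper also proves Mess's other conjecture, on bending laminations. The Fuchsian case is due to Labourie–Schlenker [LS].
* **Hyperbolic cone metrics.** Prosanov [P1] proved existence, and uniqueness for sufficiently small metrics. The Fuchsian case is due to Fillastre [Fi].
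* **Convex cores.** Diallo [Di] proved existence. Bonsante–Danciger–Maloni–Schlenker [BDMS] proved existence for convex hulls of quasicircles. Uniqueness was open in both settings. Dular–Schlenker [DS] recently proved the analogous conjecture of Thurston for hyperbolic manifolds, and note that their arguments do not appear to apply in AdS.
* **General metrics of curvature $\le-1$.** Labeni [La] proved existence when $d_+=d_-$, with Fuchsian holonomy. Uniqueness was unknown even in that case.

### New results

**Theorem A.** *Let $d_+,d_-$ be metrics of curvature $\le-1$ on $S$, in the sense of Alexandrov. There is a GHM AdS manifold with homotopic isometric embeddings of $(S,d_+)$ and $(S,d_-)$ as a past-convex and a future-convex spacelike Cauchy surface. The manifold and the embeddings are unique up to isometry.*

**Corollary B (Mess's conjecture).** *The map $(\rho_l,\rho_r)\mapsto(m_+,m_-)$ is a homeomorphism of $\mathcal T\times\mathcal T$.*

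Theorem A also gives uniqueness for all cone metrics [B+, Question 3.6], and shows that Labeni's realization is unique.

**Theorem C.** *Let $d$ be a metric of curvature $\le-1$ on $S$, and let $\rho_l\in\mathcal T$. There is a GHM AdS manifold with left holonomy $\rho_l$ in which $(S,d)$ embeds isometrically as a past-convex spacelike Cauchy surface. The manifold and the embedding are unique up to isometry.*

The smooth case of Theorem C is in [Ta, CS]. For cone metrics, existence and uniqueness for small metrics are in [P1].

Uniqueness follows from a theorem with no group action. Call an entire convex spacelike surface $\Sigma$, with ideal boundary $\Lambda$, *tame* if:

* $\Lambda$ is acausal;
* the induced metric is complete and CAT(0);
* the identity of $\Sigma$ extends to a homeomorphism from its visual compactification onto $\bar\Sigma=\Sigma\cup\Lambda$.

Isometries between tame surfaces extend to their ideal boundaries.

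**Theorem D.** *Let $f_+:\Sigma_+\to\Sigma'_+$ be an orientation-preserving isometry between tame past-convex surfaces with ideal boundaries $\Lambda,\Lambda'$.*

1. *Let $f_-:\Sigma_-\to\Sigma'_-$ be an isometry between tame future-convex surfaces with the same ideal boundaries. If $f_+=f_-$ on $\Lambda$, then $f_+$ and $f_-$ are restrictions of one ambient isometry.*
2. *If $f_+|_\Lambda$ is a Möbius map in the left coordinate of $\partial\mathrm{AdS}=\mathbb{RP}^1\times\mathbb{RP}^1$, then $f_+$ is the restriction of an ambient isometry.*

By [BDMS, §§1.4–1.5], the boundary components of the convex hull of a quasicircle are tame. So are the convex surfaces of constant curvature $K<-1$ spanning it. Hence the maps $\Psi$ and $\Psi_K$ from normalized quasicircles to normalized quasisymmetric gluing maps, proved surjective there, are bijective.

The method also works in hyperbolic geometry.

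**Theorem E.** *Let $M,M'$ be compact connected hyperbolic 3-manifolds with nonempty convex boundary, of arbitrary regularity. A homeomorphism $M\to M'$ that preserves lengths of curves in the boundary is homotopic, relative to the boundary, to an isometry.*

This was known for balls [Po], smooth strictly convex boundaries [Sc], Fuchsian manifolds [P2], generic boundaries of polyhedral type [P3], and convex cores [DS].

### Method

Place two isometric convex surfaces in the same space. Composing the isometry with a length-decreasing projection gives a map whose fixed points have nonnegative index. In AdS, the total index is $1+\omega$ for past-convex surfaces and $1-\omega$ for future-convex ones, where $\omega$ is a winding number at infinity. So $|\omega|\le1$ in every generic relative position. We show that this forces congruence.

The use of fixed point indices for rigidity follows He–Schramm [HS]. An infinitesimal relative of our count is the topological form of Vekua's argument in [PSS], which also uses generic nonvanishing along $\Lambda$. Our projection is a Lorentzian version of the Busemann–Feller and Sharafutdinov retractions. Related length comparisons appear in [Be, P1].

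## 2. Convex surfaces

### The model

On $\mathbb R^4$ put
$$u(y,z)=-y_1z_1-y_2z_2+y_3z_3+y_4z_4 .$$
AdS space is $\{u(y,y)=1\}$, with the metric induced by $-u$.

Let $B=\{p\in\mathbb S^2:p_3>0\}$, with pole $p_0$ and spherical distance $\delta$. The universal cover of AdS is $X=B\times\mathbb R$, with metric $(g_{\mathbb S^2}-dt^2)/p_3^2$. The point $(p,t)$ has position vector $(p_1,p_2,\cos t,\sin t)/p_3$. A boundary point of $\bar X=\bar B\times\mathbb R$ is represented by any positive multiple of $(p_1,p_2,\cos t,\sin t)$. We use the same letter for a point and its vector.

For $x=(p,t)$ and $y=(q,s)$ in $X$,
$$u(x,y)-1=\frac{\cos(t-s)-\cos\delta(p,q)}{p_3q_3}.\tag{2.1}$$
Two points of $\bar X$ are *timelike related* if $|t-s|>\delta(p,q)$, and *spacelike related* if $|t-s|<\delta(p,q)$. The words "above" and "below" refer to $t$.

Let $\theta$ be the angle on $\partial B$. The left and right coordinates $\alpha=\theta+t$ and $\beta=\theta-t$ identify $\partial X$ with $\mathbb R^2/\mathbb Z(2\pi,2\pi)$. Let $G_0$ be the group of lifts to $\mathbb R$ of orientation-preserving Möbius maps of $\mathbb R/2\pi\mathbb Z$. The group $G=G_0\times G_0$ acts isometrically on $X$, preserving orientation and time orientation. Each factor acts simply transitively. The action extends to $\bar X$, with $(a,b)(\alpha,\beta)=(a\alpha,b\beta)$. See [BS] for these facts.

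A *spacelike plane* is a $G$-translate of $\Pi_0=\{t=0\}$. It is the graph of a function on $B$ with Lipschitz constant less than 1. Its future unit normal $N$ is a constant vector of $\mathbb R^4$. For $\Pi_0$, this vector is $e=(0,0,0,1)$, the position vector of $(p_0,\pi/2)$.

**(2.2)** *Suppose some point of the spacelike plane $\Pi$ is not timelike related to $y\in X$. Then $u(N,y)$ is negative, zero or positive according as $y$ is below, on or above $\Pi$.*

Indeed, for $\Pi_0$ we have $|t|<\pi$ and $u(e,y)=\sin t/p_3$.

### Convexity

A *past-convex surface* is the graph $\Sigma$ of a function $h:B\to\mathbb R$ such that each point of $\Sigma$ lies on a spacelike plane that is weakly above $\Sigma$. These are the *support planes*, and their future unit normals are the *support normals*. Future-convex surfaces are defined by reversing time. These notions are $G$-invariant. We orient all graphs by projection to $B$.

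The support planes show that $|h(p)-h(q)|<\delta(p,q)$ for $p\ne q$. So $h$ extends to $\bar B$, and the strict inequality persists when one of $p,q$ is interior. The graph over $\partial B$ is the ideal boundary $\Lambda$. For $x\in\Sigma$ with support normal $N$, we obtain
$$u(N,y)\le0\quad(y\in\bar\Sigma),\qquad u(x,\xi)>0\quad(\xi\in\Lambda).\tag{2.3}$$
A *normal segment* at $x$ is a geodesic $\cos\mu\,x+\sin\mu\,N$, $0<\mu<\pi/2$, where $N$ is a support normal at $x$.

**Lemma 2.1.** *Let $\Sigma$ be the graph of a 1-Lipschitz function on $B$. Let $N$ be a future null vector at $x\in\Sigma$ with $u(N,\cdot)\le0$ on $\Sigma$. Then $\Sigma$ contains the null ray $z(s)=x-sN$, $s\ge0$.*

*Proof.* Suppose $z(s_0)\in\Sigma$. Near this point $u(N,\cdot)$ is strictly increasing in $t$, and it vanishes on the ray. For $s$ slightly larger than $s_0$, the point $z(s)$ is weakly below $\Sigma$. If it were strictly below, the point $y\in\Sigma$ vertically above it would satisfy $u(N,y)>0$. So $z(s)\in\Sigma$. Since $\Sigma$ is closed, it contains the whole ray. ∎

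For a past-convex surface, let $\partial h(p)$ be the set of $v\in T_pB$ with $|v|\le1$ such that the vector $N=(v,1)$ at $(p,h(p))$ satisfies $u(N,\cdot)\le0$ on $\Sigma$. This set is nonempty, compact and convex, and $p\mapsto\partial h(p)$ has closed graph. By Lemma 2.1, its elements satisfy $|v|<1$. By (2.2), they are exactly the slopes of the support planes.

The support planes over a compact subset of $B$ therefore form a compact family. On that subset $h$ has Lipschitz constant less than 1, so $u(x,y)-1$ is comparable to $\delta(p,q)^2$. Formula (2.1) also shows that if $x,y_n\in\Sigma$ and $u(x,y_n)\to1$, then $y_n\to x$.

The induced distance $d_\Sigma$ is the infimum of lengths of Lipschitz curves in $\Sigma$. It is locally bi-Lipschitz to $\delta$. The squared speed of a Lipschitz curve $c$ is, almost everywhere,
$$\lim_{\varepsilon\to0}2\varepsilon^{-2}\big(u(c(s),c(s+\varepsilon))-1\big).$$
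These remarks give the following.

**(2.4)** *Let $\psi$ map an open subset of one past-convex surface into another, with $u(\psi x,\psi y)-1\le k^2(u(x,y)-1)$. Then $\psi$ is locally Lipschitz and multiplies lengths by at most $k$.*

## 3. A length-decreasing projection

**Lemma 3.1.** *Let $\Sigma,\Sigma'$ be past-convex surfaces, the graphs of $h,h'$. Let $L$ be the graph of $\min(h,h')$, which is also past-convex.*

1. *There is a map $\psi:L\to\Sigma$ such that $\psi(x)$ is in the causal future of $x$, and $u(\psi x,\psi y)\le u(x,y)$. In particular, $\psi$ is the identity on $L\cap\Sigma$.*
2. *Suppose $x_0\in\Sigma$ lies on a normal segment at $o\in\Sigma'$. There are $k<1$ and a neighbourhood $U$ of $o$ in $\Sigma'$ with the following property. For all $A\in G$ near the identity, $U$ is strictly below $A\Sigma$, and the map $\psi_A$ for the pair $(A\Sigma,\Sigma')$ can be chosen so that*
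$$u(\psi_Ax,\psi_Ay)-1\le k^2\big(u(x,y)-1\big)\qquad(x,y\in U),$$
*with $\psi_A(o)\to x_0$ as $A\to1$.*

*Proof.* We use the following observation. Let $y_1(\tau),y_2(\tau)$ be locally Lipschitz curves that lie, for each $\tau$, on a common past-convex surface $L_\tau$. Suppose each velocity is almost everywhere a nonnegative multiple of a support normal of $L_\tau$. Then (2.3) gives
$$\frac d{d\tau}u(y_1,y_2)=u(\dot y_1,y_2)+u(y_1,\dot y_2)\le0.\tag{3.1}$$

Choose $o\in\Sigma'$ and a support plane at $o$. In part 2, take those defining the given normal segment. Normalize them to be $o=(p_0,0)$ and $\Pi_0$. Then $-\pi/2<h'\le0$ on $B$. We join each $x\in\Sigma'$ to $e$ by a future timelike curve $c_x$, built in two stages.

*First stage.* Starting from $x$, solve
$$\dot p\in\partial h'(p),\qquad \dot t=1$$
until $t=0$. A bounded differential inclusion with closed graph and nonempty compact convex values has local solutions, and they continue while they remain in a compact set [AC, Ch. 2, §1]. Choose one solution for each $x$.

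A support plane of slope $\dot p$ touches the graph of $h'$ from above. Hence $h'\circ p$ has derivative $|\dot p|^2$ almost everywhere. So $\tau=t-h'(p)$ has derivative $1-|\dot p|^2$, which is locally bounded away from zero. Use $\tau$ as the parameter, and keep the curve constant once it reaches $\Pi_0$.

The curve then lies on the graph of $\min(h'+\tau,0)$ and moves along support normals. Apply (3.1) to it and to the constant curve $o$. This shows that $\cos t/p_3$ does not increase. Since $t$ stays in a compact subset of $(-\pi/2,0]$, the point $p$ stays in a compact subset of $B$. So the solution reaches $\Pi_0$, at a point $q(x)$ and a parameter $\tau<\pi/2$. By (3.1),
$$u(q(x),q(y))\le u(x,y).\tag{3.2}$$

*Second stage.* Follow the geodesic $\cos\mu\,q(x)+\sin\mu\,e$ for $0\le\mu\le\pi/2$. For $\mu<\pi/2$ it lies on the graph of $h_\mu(p)=\arcsin(p_3\sin\mu)$ and is normal to it. This spacelike graph is past-convex by (2.2), since for $q,q'\in\Pi_0$,
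$$u(-\sin\mu\,q+\cos\mu\,e,\ \cos\mu\,q'+\sin\mu\,e)=\sin\mu\cos\mu\,\big(1-u(q,q')\big)\le0 .$$

*Proof of 1.* If $e$ is on or below $\Sigma$, then $\Sigma'$ is strictly below $\Sigma$. In that case take $\psi\equiv(p_0,h(p_0))$.

Otherwise, for $x\in L\setminus\Sigma$, stop $c_x$ when it first meets $\Sigma$, and call that point $\psi(x)$. For $x\in L\cap\Sigma$, use the constant curve. The stopped curves lie on the graphs of $\min(h'+\tau,0,h)$ during the first stage, and of $\min(h_\mu,h)$ during the second. They move only along support normals of these graphs. So (3.1) applies.

*Proof of 2.* Here $x_0=(p_0,\mu_0)$ with $0<\mu_0<\pi/2$, and $c_o$ is vertical. By (3.2), $q(x)\to o$ as $x\to o$. So, for $U$ small and $A$ near the identity, each curve $c_x$ with $x\in U$ meets $A\Sigma$ in the second stage, at a parameter in $(\mu_0/2,\pi/2)$. If $\mu,\mu'$ are these parameters for $x,y$, then
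$$u(\psi_Ax,\psi_Ay)=\cos\mu\cos\mu'\,\big(u(q(x),q(y))-1\big)+\cos(\mu-\mu').$$
By (3.2), we can take $k=\cos(\mu_0/2)$. Finally, $\psi_A(o)$ is the point of $A\Sigma$ over $p_0$, which tends to $x_0$. ∎

## 4. The index inequality

Let $g$ be a continuous self-map of a disc or circle. For an open and closed subset $F$ of its fixed set, write $\operatorname{ind}(g,F)$ for the fixed point index [Do, Ch. VII]. For a disc, this is the planar index of $g$ precomposed with a retraction onto the disc, and the total index is 1.

**Lemma 4.1.** *Let $g$ be an orientation-preserving homeomorphism of the closed unit disc $D$, and let $F$ be open and closed in its fixed set. Then*
$$\operatorname{ind}(g,F)-\operatorname{ind}(g^{-1},F)=\operatorname{ind}(g|_{\partial D},F\cap\partial D).$$

*Proof.* An orientation-preserving homeomorphism $\varphi$ of the plane has the same indices as its inverse, because
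$$\deg(\mathrm{id}-\varphi^{-1},\varphi(O))=\deg(\varphi-\mathrm{id},O)=\deg(\mathrm{id}-\varphi,O).$$

Choose a relatively open $U\subset D$ containing $F$ whose closure contains no other fixed points. Put
$$\hat U=U\cup\{rz:z\in U\cap\partial D,\ 1\le r<3\}.$$
For continuous $\chi:[1,\infty)\to[1,\infty)$ with $\chi(1)=1$, extend $g$ by $g_\chi(rz)=\chi(r)g(z)$. If $\chi(3)\ne3$, then $g_\chi$ has no fixed point on $\partial\hat U$. Its index in $\hat U$ depends only on the sign of $\chi(3)-3$.

When $\chi(3)<3$, this index is $\operatorname{ind}(g,F)$, as we see by taking $\chi\equiv1$. When $\chi(r)=2r-1$, it is $\operatorname{ind}(g^{-1},F)$, as we see by passing to the inverse.

Now choose $\chi$ equal to $2r-1$ near 1, with $\chi(r)>r$ on $(1,2)$ and $\chi(r)<r$ on $(2,3]$. The fixed set in $\hat U$ has two parts. The part $F$ has index $\operatorname{ind}(g^{-1},F)$. The part $2(F\cap\partial D)$ is radially attracting, so by the product formula it has index $\operatorname{ind}(g|_{\partial D},F\cap\partial D)$. The sum is $\operatorname{ind}(g,F)$. ∎

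Let $f:\Sigma\to\Sigma'$ be an orientation-preserving isometry between tame surfaces, both past-convex or both future-convex. Parametrize the lift of $\Lambda$ to $\mathbb R^2$ by $(\alpha(\sigma),\beta(\sigma))$, with $\theta$ increasing. Let $(\alpha'(\sigma),\beta'(\sigma))$ be a lift of its image under $f$. By acausality, all four functions are strictly increasing. Each increases by $2\pi$ over a period.

For $A=(a,b)\in G$, consider the closed plane curve
$$V_A=(a\alpha'-\alpha,\ b\beta'-\beta).$$
Call $A$ *admissible* if $Af$ has no fixed point on $\Lambda$. Equivalently, $V_A$ avoids $\mathbb Z(2\pi,2\pi)$. For such $A$ put
$$\omega(A)=\sum_{j\in\mathbb Z}\operatorname{wind}\big(V_A,(2\pi j,2\pi j)\big).$$
This function is locally constant on the open set of admissible elements, and it depends only on $f|_\Lambda$.

In the past-convex case, call $A\in G$ *matching* if there is $x\in\Sigma$ such that either

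* $x$ lies on a normal segment of $A\Sigma'$ at $Af(x)$, or
* $Af(x)$ lies on a normal segment of $\Sigma$ at $x$.

A matching element need not be admissible.

**Proposition 4.2.** *If the surfaces are past-convex, then $\omega(A)\ge-1$ for all admissible $A$. Moreover, each matching element has a neighbourhood in which all admissible $A$ satisfy $\omega(A)\ge0$. If the surfaces are future-convex, then $\omega(A)\le1$ for all admissible $A$.*

*Proof.* Time reversal exchanges $\alpha$ and $\beta$, so it changes the sign of $\omega$. It suffices to treat the past-convex case.

Fix $a$. For each $x\in\Sigma$ there is exactly one $b$ with $(a,b)f(x)=x$, and it is a locally Lipschitz function of $x$. These $b$ form a null set in the three-dimensional group $G_0$. After a small perturbation, which does not change $\omega$, we may therefore assume that $Af$ has no fixed point on $\bar\Sigma$.

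Let $h,h'$ be the height functions of $\Sigma$ and $A\Sigma'$. Identify all closed graphs with $\bar B$, and $\bar B$ with the unit disc. Then $Af$ becomes an orientation-preserving homeomorphism $g$. Its fixed set is the disjoint union of the compact sets
$$F_-=\operatorname{Fix}g\cap\{h'<h\},\qquad F_+=\operatorname{Fix}g\cap\{h'>h\}.$$

The points of $F_-\cap\partial B$ are those where $V_A$ meets one of the rays $(2\pi j,2\pi j)+\mathbb R_{>0}(-1,1)$. Their index for $g|_{\partial B}$ is the counterclockwise intersection number of $V_A$ with these rays, which is $\omega(A)$. The total index of $g^{-1}$ is 1, so Lemma 4.1 gives
$$\operatorname{ind}(g,F_-)+\operatorname{ind}(g^{-1},F_+)=1+\omega(A).\tag{4.1}$$
Exchanging the two surfaces exchanges the two terms on the left. We show that the first is nonnegative.

Choose $x_0\in\Sigma$. For $y\in\bar\Sigma$, let $r_n(y)$ be the point of the intrinsic geodesic from $x_0$ to $y$ at distance
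$$\min\big(n,\ (1-1/n)\,d_\Sigma(x_0,y)\big)$$
from $x_0$. By tameness, $r_n:\bar\Sigma\to\Sigma$ is continuous and tends uniformly to the identity of $\bar\Sigma$. Since $\Sigma$ is CAT(0), $r_n$ is $(1-1/n)$-Lipschitz on $\Sigma$ [BH, II.2].

Lemma 3.1 gives a continuous map $\psi:B\to B$, equal to the identity on $\{h\le h'\}$. Put
$$\Phi_n=r_n\circ\psi\circ g\circ r_n,\qquad O_n=\{p\in\bar B:(h-h')(g(r_np))>0\}.$$
The function $|p-gp|+|(h-h')(gp)|$ has a positive minimum on $\bar B$. It follows that, for large $n$, $\operatorname{Fix}g\cap O_n=F_-$, and $|p-gp|$ has a positive lower bound independent of $n$ on the frontier of $O_n$ in $\bar B$.

On that frontier $\Phi_n=r_ngr_n$, which tends uniformly to $g$. So for large $n$, the linear homotopy gives
$$\operatorname{ind}(g,F_-)=\operatorname{ind}(\Phi_n,\operatorname{Fix}\Phi_n\cap O_n).$$
Every fixed point of $\Phi_n$ in $O_n$ lies in $B$. By (2.4), $\Phi_n$ is a strict contraction for $d_\Sigma$ near that point. The fixed point is thus isolated, and the geodesic homotopy to a constant map shows that its index is 1. Hence $\operatorname{ind}(g,F_-)$ equals the number of fixed points of $\Phi_n$ in $O_n$. By (4.1), $\omega(A)\ge-1$.

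Now let $A_0$ be matching. By symmetry, assume that $x_0$ lies on a normal segment at $A_0f(x_0)$. Centre $r_n$ at this point. Apply Lemma 3.1(2) to $(A_0A^{-1}\Sigma,A_0\Sigma')$ and transport the result by $AA_0^{-1}$.

We obtain $k<1$ and a closed ball $D_0\subset\Sigma$ of radius $\varepsilon$ about $x_0$, both independent of $A$ near $A_0$, such that:

* $Af(D_0)$ is strictly below $\Sigma$;
* $\psi g$ is $k$-Lipschitz on $D_0$;
* $\psi g$ moves $x_0$ by less than $(1-k)\varepsilon$.

Then $D_0\subset O_n$ and $\Phi_n(D_0)\subset D_0$. So $\Phi_n$ has a fixed point in $O_n$, and (4.1) gives $\omega(A)\ge0$. ∎

## 5. Rigidity

**Proposition 5.1.** *Let $f:\Sigma\to\Sigma'$ be an orientation-preserving isometry between tame past-convex surfaces. If $\omega(A)\le1$ for every admissible $A$, then $f$ is the restriction of an element of $G$.*

*Proof.* The hypothesis is unchanged when $f$ is composed with an element of $G$.

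Choose the parameter on $\Lambda$ to be $\sigma=\alpha+\beta+\alpha'+\beta'$. The four functions are then Lipschitz. Call a point of $\Lambda$ *regular* if all four are differentiable there. Regular points are dense, and at a regular point the four derivatives are not all zero. These properties persist when we compose $f$ with an element of $G$ and keep the parameter.

**Step 1. Positions fixing two regular points are not matching.**

Let $\xi\ne\eta$ be regular, with parameters $\sigma_1,\sigma_2$ in one period. Compose $f$ with an element of $G$ so that $\alpha'(\sigma_i)=\alpha(\sigma_i)$ and $\beta'(\sigma_i)=\beta(\sigma_i)$. Let $H\cong\mathbb R^2$ be the group of pairs $(a,b)$ in which $a$ fixes both $\alpha(\sigma_i)$ and $b$ fixes both $\beta(\sigma_i)$. We claim that no element of $H$ is matching.

For $A\in H$, the curve $V_A$ lies in $(-2\pi,2\pi)^2$ and vanishes at $\sigma_1,\sigma_2$. For any other $\sigma$ in the period, exactly one $A\in H$ has $V_A(\sigma)=0$. This $A$ is a locally Lipschitz function of $\sigma$. So, for almost every $A\in H$, the curve $V_A$ has no other zero.

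Also, for almost every $A\in H$, both velocities $v_i=\frac{dV_A}{d\sigma}(\sigma_i)$ are nonzero. Indeed, the derivatives of $a$ and $b$ at $\alpha(\sigma_i)$ and $\beta(\sigma_i)$ are coordinates on $H$, and $v_i$ is a nonzero affine function of them.

Fix $A$ with both properties. Let $w_i$ be $v_i$ rotated by $\pm\pi/2$, with the two signs chosen independently. Regard the Lie algebra of $G$ as a space of vector fields on the $(\alpha,\beta)$-plane. It contains a field $Y$ with values $w_1,w_2$ at $\xi,\eta$, because these points have distinct left coordinates and distinct right coordinates. As $(\sigma,\varepsilon)\to(\sigma_i,0)$,
$$V_{\exp(\varepsilon Y)A}(\sigma)=(\sigma-\sigma_i)v_i+\varepsilon w_i+o(|\sigma-\sigma_i|+\varepsilon).$$
Thus $\exp(\varepsilon Y)A$ is admissible for small $\varepsilon>0$.

The sign of $w_i$ decides on which side of the origin the $i$-th strand passes. Changing it changes the winding number by one. The four choices therefore give winding numbers $m-1,m,m,m+1$ for some integer $m$. By hypothesis $m+1\le1$, so $m-1\le-1$.

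So $A$ is a limit of admissible elements with $\omega\le-1$. By density, the same holds for every element of $H$. Proposition 4.2 proves the claim.

**Step 2. An invariant is preserved.**

For spacelike related boundary points $\xi,\eta$ and a vector $y$, put
$$Q(y,\xi,\eta)=\frac{2\,u(y,\xi)\,u(y,\eta)}{u(\xi,\eta)} .$$
The denominator is positive, and $Q$ does not depend on the scaling of $\xi$ or $\eta$. Write primes for images under $f$.

We claim that, given $x\in\Sigma$ and $\xi_0\in\Lambda$, there is a neighbourhood $I$ of $\xi_0$ in $\Lambda$ such that
$$Q(x,\xi,\eta)=Q(x',\xi',\eta')\qquad\text{for all distinct }\xi,\eta\in I.\tag{5.1}$$

Fix $\zeta\in\Lambda\setminus\{\xi_0\}$. The function $u(\cdot,\xi_0)$ is positive on the straight segment from $x$ to $\zeta$ in $\mathbb R^4$. Also $u(\xi,\eta)\to0$ as $\xi,\eta\to\xi_0$. So, for $I$ small, this segment lies in
$$W=\{y:\ u(y,\xi)>0,\ u(y,\eta)>0,\ Q(y,\xi,\eta)>u(y,y)\}.$$
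Shrink $I$ so that the corresponding statement holds for $x',\zeta',\xi',\eta'$.

By continuity it suffices to prove (5.1) for regular $\xi,\eta$. Normalize $f$ as in Step 1, and scale the vectors so that $u(\xi,\eta)=2$. Complete $z_1=u(\cdot,\xi)$ and $z_2=u(\cdot,\eta)$ to linear coordinates in which
$$u(y,y)=z_1z_2+z_3z_4.$$
Then $Q=z_1z_2$ and $W=\{z_1>0,\ z_2>0,\ z_3z_4<0\}$. The group $H$ acts by the matrices $\operatorname{diag}(s,s^{-1},t,t^{-1})$ with $s,t>0$, and it preserves each of the two components of $W$.

As noted in Step 1, $\zeta$ and $\zeta'$ lie in one $H$-orbit. Hence $x$ and $x'$ lie in the same component of $W$.

Suppose $Q(x)>Q(x')$, and note that $Q(x')>1$. Follow a normal segment $y(\mu)=\cos\mu\,x+\sin\mu\,N$. By (2.3), $z_1(N)\le0$ and $z_2(N)\le0$, so $Q(y(\mu))$ reaches zero no later than $\mu=\pi/2$. There is therefore a first $\mu\in(0,\pi/2)$ with $Q(y(\mu))=Q(x')$. Up to this time the segment stays in $W$.

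The vectors $y(\mu)$ and $x'$ have the same products $z_1z_2$ and $z_3z_4$, and their coordinates have the same signs. So $y(\mu)=Ax'$ as vectors, for some $A\in H$.

This equality also holds in $X$. Indeed, both points lie in the set of points spacelike related to $\xi$. That set is a component of $\{u(\cdot,\xi)>0\}$, and the position vector is injective on it. Thus $A$ is matching, contrary to Step 1.

If $Q(x)<Q(x')$, use a normal segment at $x'$ in the same way. This proves (5.1).

**Step 3. Linear algebra.**

Fix $x_0\in\Sigma$. Scale the boundary vectors so that $u(x_0,\xi)=u(x_0',\xi')=1$ for all $\xi\in\Lambda$. By (5.1), $u(\xi,\eta)=u(\xi',\eta')$ whenever $\eta$ is close to $\xi$.

For any $x\in\Sigma$, put $\kappa(\xi)=u(x',\xi')/u(x,\xi)>0$. By (5.1), $\kappa(\xi)\kappa(\eta)=1$ for $\eta\ne\xi$ close to $\xi$. Letting $\eta\to\xi$ gives
$$u(x,\xi)=u(x',\xi')\qquad(x\in\Sigma,\ \xi\in\Lambda).\tag{5.2}$$

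Let $x\to\eta\in\Lambda$ in (5.2), rescaling $x$ and $x'$ so that they converge. We find that $u(\eta,\xi)/u(\eta',\xi')$ is independent of $\xi\ne\eta$. It equals 1 for $\xi$ near $\eta$. So (5.2) holds for all $x\in\bar\Sigma$.

Move both surfaces by $G$ so that $f$ fixes three points $\xi_1,\xi_2,\xi_3$ of $\Lambda$, lying on $\partial\Pi_0$. Their pairwise products are preserved, so $\xi_i'=\xi_i$ as vectors. They span $e^\perp$. By (5.2), each $x\in\bar\Sigma$ satisfies $x'=x$ or $x'=Rx$, where $R(p,t)=(p,-t)$. As in Step 2, equality of vectors gives equality of points.

If $\Lambda=\partial\Pi_0$, then also $\Lambda'=\partial\Pi_0$. The support planes of both surfaces are then weakly above $\Pi_0$, and hence so are both surfaces. This forces $x'=x$.

Otherwise $\Lambda$ spans $\mathbb R^4$. Applying (5.2) with a fourth independent vector gives $f=\mathrm{id}$ or $f=R$. If $f=R$, then $\Sigma$ is both past-convex and future-convex. It is then a plane, and $\Lambda$ does not span $\mathbb R^4$. So $f=\mathrm{id}$. ∎

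**Proof of Theorem D.** (1) The maps $f_+$ and $f_-$ define the same function $\omega$. Proposition 4.2 for $f_-$ gives $\omega\le1$. So $f_+$ is the restriction of an element of $G$, by Proposition 5.1. Reversing time gives the same conclusion for $f_-$. The two isometries agree on $\Lambda$, which projects onto both factors of $\mathbb{RP}^1\times\mathbb{RP}^1$, so they coincide.

(2) Here $\alpha'=a_0\alpha$ for some $a_0\in G_0$. Let $A=(a,b)$ be admissible. After a perturbation, $aa_0$ projects to a nontrivial Möbius map. The first coordinate of $V_A$ then lies in $2\pi\mathbb Z$ at most twice per period. A closed curve with winding number $w$ about a point meets the vertical line through that point at least $2|w|$ times. So $|\omega(A)|\le1$, and Proposition 5.1 applies. ∎

## 6. Closed surfaces

Put $\Gamma=\pi_1S$. We recall the description of GHM manifolds [Me, BS].

A pair $\rho=(\rho_l,\rho_r)$ of Fuchsian holonomies preserves an acausal circle $\Lambda_\rho$, the graph of their boundary conjugacy. This circle depends continuously on $\rho$ and is equivariantly homeomorphic to $\partial\Gamma$. Lift it to $\partial X$, and lift the action so that it preserves the lifted circle.

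The manifold is the quotient of the set of points spacelike related to all of $\Lambda_\rho$. Its convex spacelike Cauchy surfaces are the quotients of the invariant convex surfaces with boundary $\Lambda_\rho$. These include the boundary components of the convex core. Every past-convex one lies weakly above the core, and every future-convex one lies weakly below it.

A realization of a metric $d$ is thus an equivariant isometry $\iota$ from the universal cover $(\tilde S,\tilde d)$ onto such a surface $\Sigma$.

### Uniqueness in Theorems A and C

The space $(\tilde S,\tilde d)$ is complete and CAT($-1$), with visual boundary $\partial\Gamma$ [BH].

Suppose $\gamma_n$ and $\gamma_n^{-1}$ converge in $\partial\Gamma$, to points corresponding to $\xi^+,\xi^-\in\Lambda_\rho$. Both $\rho_l(\gamma_n)$ and $\rho_r(\gamma_n)$ converge projectively to matrices of rank one. So $\rho(\gamma_n)$ converges projectively to $y\mapsto u(y,\xi^-)\xi^+$. Since $u(\cdot,\xi^-)>0$ on $\Sigma$, we have $\rho(\gamma_n)x\to\xi^+$ uniformly for $x$ in compact subsets of $\Sigma$.

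By cocompactness, $\iota$ extends continuously by the equivariant homeomorphism $\partial\Gamma\to\Lambda_\rho$. Hence $\Sigma$ is tame, and the boundary values of $\iota$ depend only on $\rho$.

Given two realizations $\iota_\pm$ and $\iota'_\pm$ in Theorem A, the isometries $\iota_\pm'\iota_\pm^{-1}$ preserve orientation and agree on $\Lambda_\rho$. By Theorem D(1), they are restrictions of one ambient isometry. It conjugates the two actions on the boundary circles, and therefore conjugates the holonomies. For Theorem C, use Theorem D(2) in the same way. ∎

### Existence in Theorems A and C

We use three known results.

* **Approximation** [La, Theorem 4.2]. A metric of curvature $\le-1$ on $S$ is a uniform limit of metrics on $S$ isometric to smooth Riemannian metrics of curvature $<-1$.
* **Smooth existence** [Ta]. The existence statements of Theorems A and C hold for smooth metrics of curvature $<-1$, with smooth surfaces.
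* **Properness.** The map $\rho\mapsto(m_+,m_-)$ is continuous and proper [Di]. The map $\rho\mapsto(\rho_l,m_+)$ is a homeomorphism, by the earthquake theorem and Mess's description of $\rho_l,\rho_r$ as opposite earthquakes of $m_+$ [Me].

Approximate the prescribed metrics and realize the approximations, with holonomies $\rho_n$. We describe the past-convex side, writing $d_n\to d$ and $\iota_n:(\tilde S,\tilde d_n)\to\Sigma_n$. The other side is identical.

Subdividing geodesics into pieces of a fixed small length shows that
$$|\tilde d_n-\tilde d|\le\varepsilon_n(1+\tilde d),\qquad\varepsilon_n\to0.\tag{6.1}$$

*The holonomies subconverge.* Lemma 3.1 gives a 1-Lipschitz map $\psi$ from the upper boundary of the convex hull of $\Lambda_{\rho_n}$ to $\Sigma_n$. Let $x$ be a point of that boundary. It is spacelike related to $\Lambda_{\rho_n}$, so its causal future meets $\Sigma_n$ in a compact set $Z$. For $\gamma\in\Gamma$, we have $\psi(\gamma^jx)\in\gamma^jZ$.

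Letting $j\to\infty$ gives $\ell_{m_+(\rho_n)}\ge\ell_{d_n}$, where $\ell$ denotes the marked length spectrum. Fix $m_0\in\mathcal T$. By (6.1) and the Švarc–Milnor lemma, $\ell_{d_n}\ge c\,\ell_{m_0}$ for some $c>0$ and all large $n$.

The set $\{m\in\mathcal T:\ell_m\ge c\,\ell_{m_0}\}$ is compact. Indeed, by Mumford's compactness theorem it is covered by mapping class translates of one compact set. Each mapping class needed sends a fixed filling system of curves to one of bounded $m_0$-length, so finitely many suffice.

Thus $m_+(\rho_n)$ stays in a compact set. In Theorem A the same is true of $m_-(\rho_n)$, and in Theorem C the left holonomy is fixed. By properness we may assume $\rho_n\to\rho$ and $\Lambda_{\rho_n}\to\Lambda_\rho$.

We may also assume that the 1-Lipschitz height functions $h_n$ converge uniformly on $\bar B$ to a function $h$. Its graph $\Sigma$ is $\rho$-invariant, with boundary $\Lambda_\rho$.

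*The inverse maps subconverge.* A unit-speed geodesic $c$ of the smooth surface $\Sigma_n$ satisfies $\ddot c=c-\kappa N$ with $\kappa\ge0$. By (2.3), the function $w(s)=u(c(0),c(s))$ satisfies $\ddot w\ge w$, with $w(0)=1$ and $\dot w(0)=0$. Hence $w(s)\ge\cosh s$. So the maps $j_n=\iota_n^{-1}$ satisfy
$$\cosh\tilde d_n(j_nx,j_ny)\le u(x,y).$$

Let $x_n\in\Sigma_n$ be the point over $p_0$. By this inequality, each element of a finite generating set of $\Gamma$ moves $j_n(x_n)$ a bounded distance. Since $\Gamma$ fixes no point of $\partial\Gamma$, the points $j_n(x_n)$ stay in a compact set.

By (6.1) and the Arzelà–Ascoli argument, a subsequence of $j_n$, viewed as maps on $B$, converges locally uniformly. The limit is a continuous equivariant map $j:\Sigma\to\tilde S$ with
$$\cosh\tilde d(jx,jy)\le u(x,y).\tag{6.2}$$

The existence of $j$ implies that $\Gamma$ acts freely and properly discontinuously on $\Sigma$. The quotient is a surface with fundamental group $\Gamma$, so it is closed. Therefore $j$ is proper. It is also onto, since it induces a homotopy equivalence of closed surfaces.

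*The limit is past-convex.* Let $x\in\Sigma$. Take a limit $v$ of the slopes of $\Sigma_n$ over the same point of $B$. Then $|v|\le1$, and $N=(v,1)$ satisfies $u(N,\cdot)\le0$ on $\Sigma$.

If $|v|=1$, Lemma 2.1 gives a complete null ray in $\Sigma$. By (6.2), $j$ is constant on this ray, which contradicts properness. So $|v|<1$, and (2.2) gives a spacelike support plane at $x$.

*The limit has the prescribed metric.* By (6.2), $j$ does not increase lengths. So $\tilde d(jx,jy)\le d_\Sigma(x,y)$.

For the reverse inequality, translate $\Sigma_n$ downward by $\sup|h_n-h|$. Lemma 3.1 gives a 1-Lipschitz map $\psi_n$ from the translate to $\Sigma$. Given $x,y\in\Sigma$, let $x_n,y_n$ be the points of the translate over the same points of $B$.

Every limit of $\psi_n(x_n)$ in $\bar\Sigma$ is causally related to $x$, so it equals $x$. The same holds for $y$. Hence
$$d_\Sigma(x,y)=\lim d_\Sigma(\psi_nx_n,\psi_ny_n)\le\tilde d(jx,jy).$$
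Thus $j$ is an isometry, and $j^{-1}$ is the required realization. ∎

**Proof of Corollary B.** The map is injective by Theorem A. It is continuous, proper and surjective by [Di]. ∎

## 7. Hyperbolic manifolds

Here the nearest-point projection replaces Lemma 3.1. We use the Klein model of $\mathbb H^3$, with distance $d$. For a closed convex set $C$ with nonempty interior, let $K$ be its closure in the closed unit ball, and put $\Lambda=K\cap\mathbb S^2$. Then $\partial K=\partial C\cup\Lambda$ is a topological sphere.

**Theorem 7.1.** *Let $f:\partial K\to\partial K'$ be a homeomorphism that maps $\partial C$ onto $\partial C'$ and preserves lengths of curves there. Suppose the graph of $f|_\Lambda$ has zero 2-dimensional Hausdorff measure in $\mathbb S^2\times\mathbb S^2$. Then $f$ is the restriction of an isometry of $\mathbb H^3$.*

The case $\Lambda=\emptyset$ is Pogorelov's theorem in $\mathbb H^3$, which we do not use. A related theorem for sets $\Lambda$ of zero length is in [LLR].

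*Proof.* After a reflection, assume that $f$ preserves orientation. Let $\pi,\pi'$ be the nearest-point retractions onto $K,K'$. They are continuous on the closed ball. At distance at least $r$ from the convex set, they multiply lengths by at most $1/\cosh r$ [EM].

For $x\in\partial C$, choose outward unit support normals $\nu$ at $x$ and $\nu'$ at $f(x)$. For $\lambda\in\mathbb R$, put
$$y=\exp_x\big(\max(\lambda,0)\,\nu\big),\qquad y'=\exp_{f(x)}\big(\max(-\lambda,0)\,\nu'\big).\tag{7.1}$$
Say that $A\in\operatorname{Isom}^+(\mathbb H^3)$ has a *contact* at $x$ if $y=Ay'$ for some such choices. Call the contact *proper* if $\lambda\ne0$.

Proper contacts correspond to fixed points of $Af\pi$ in $\mathbb H^3\setminus C$ and of $A^{-1}f^{-1}\pi'$ in $\mathbb H^3\setminus C'$. Both maps are local strict contractions there. These fixed points are therefore isolated, have index 1, and persist when $A$ is perturbed.

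**Step 1. Almost every $A$ has exactly two proper contacts.**

For almost every $A$, the map $Af$ has no fixed point on $\partial K$. Indeed, those $A$ with a fixed point on $\partial C$ are covered by countably many Lipschitz images of 5-dimensional sets. Those with a fixed point on $\Lambda$ are covered by countably many Lipschitz images of subsets of $\operatorname{graph}(f|_\Lambda)\times[0,1]^4$. Both sets are null in the 6-dimensional isometry group.

Take such an $A$ and replace $f$ by $Af$. Let $w$ be the degree of $x\mapsto x-f(x)$, as a map $\partial K\to\mathbb R^3\setminus\{0\}$. On $\mathbb S^2$ the field $y-f\pi(y)$ points strictly outward, so it has degree 1. Hence $f\pi$ has exactly $1-w$ fixed points in $\mathbb H^3\setminus C$.

Negation in $\mathbb R^3$ has degree $-1$, so $x'\mapsto x'-f^{-1}(x')$ has degree $-w$ on $\partial K'$. Hence $f^{-1}\pi'$ has exactly $1+w$ fixed points in $\mathbb H^3\setminus C'$. The total is two.

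It follows that *no $A$ has contacts at three distinct points, two of them proper*. Otherwise a small perturbation would make the third contact proper, and all three would persist on an open set of isometries.

**Step 2. Among any three distinct points of $\partial C$, some pair has its distance $d$ preserved by $f$.**

Let the points be $x_1,x_2,x_3$. Fix normals, and define $y_i,y_i'$ by (7.1) with parameters $\lambda_i$. Define $E:\mathbb R^3\to\mathbb R^3$ by
$$E_{ij}(\lambda)=d(y_i,y_j)-d(y_i',y_j').$$
We claim that the zeros of the homotopy $\big((1-s)E_{ij}+s(\lambda_i+\lambda_j)\big)_{i<j}$, $0\le s\le1$, form a bounded set.

Two of the parameters have the same weak sign, say $\lambda_1,\lambda_2\ge0$; the other cases are symmetric. Normal rays from distinct points have distinct ideal endpoints, since $\pi$ sends each endpoint to the foot of its ray. So $E_{12}$ and $\lambda_1+\lambda_2$ both tend to $+\infty$ with $\max(\lambda_1,\lambda_2)$. This bounds $\lambda_1,\lambda_2$ at a zero. Then $E_{13}$ and $\lambda_1+\lambda_3$ both tend to $\pm\infty$ as $\lambda_3\to\pm\infty$, which bounds $\lambda_3$.

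The linear map $(\lambda_i+\lambda_j)_{i<j}$ is invertible. So $E$ has a zero, by degree theory. At this zero the two triangles are congruent by an orientation-preserving isometry, which has contacts at all three points. By Step 1, two parameters $\lambda_i,\lambda_j$ vanish. Then $d(x_i,x_j)=d(fx_i,fx_j)$.

**Step 3. All distances are preserved.**

Suppose not. Choose disjoint open discs $U_1,U_2\subset\partial C$ such that no pair in $U_1\times U_2$ has its distance preserved. By Step 2, $f$ preserves distances within each $U_i$. Also, for each $x\in\partial C$, it preserves either all distances from $x$ to points of $U_1$, or all distances from $x$ to points of $U_2$.

Let $A_i$ be an isometry extending $f|_{U_i}$. If $U_i$ is planar, choose $A_i$ to send the side containing $C$ to the side containing $C'$. In either case $A_i$ sends some interior point of $C$ to an interior point of $C'$. (For nonplanar $U_i$, take an interior point of its convex hull.) Since $f$ preserves orientation, so does $A_i$.

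If $f$ preserves the distances from $x$ to all points of $U_i$, then $f(x)=A_ix$. Moreover $\partial C$ is dense in $\partial K$, because $\Lambda$ has zero area. So the closed sets $\{f=A_1\}$ and $\{f=A_2\}$ cover $\partial K$.

Their intersection is fixed by the nontrivial orientation-preserving isometry $A_1^{-1}A_2$, so it lies in a line. A line meets $\partial K$ in a segment or in at most two points. The complement of that line in $\partial K$ is therefore connected and dense. It follows that $f=A_1$ everywhere or $f=A_2$ everywhere, a contradiction.

Thus $f$ preserves all distances on $\partial C$, and so extends to an isometry of $\mathbb H^3$. ∎

**Proof of Theorem E.** Write $M=C/\Gamma$ and $M'=C'/\Gamma'$, where $C,C'\subsetneq\mathbb H^3$ are closed convex sets. The homeomorphism lifts to a quasi-isometry $C\to C'$, equivariant for an isomorphism $\gamma\mapsto\gamma'$. The lift extends to a homeomorphism $K\to K'$. Let $f$ be its restriction to $\partial K$.

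Fix $o\in C$ and $o'\in C'$. For $\xi\in\Lambda$, the ray $[o,\xi)$ passes within a fixed distance of $\gamma o$ for infinitely many $\gamma$. By stability of quasi-geodesics, $[o',f\xi)$ passes within a fixed distance of the corresponding points $\gamma'o'$.

So every point of the graph of $f|_\Lambda$ lies in infinitely many members of a family of sets indexed by $\Gamma$, with diameters
$$O\big(e^{-d(o,\gamma o)}+e^{-d(o',\gamma'o')}\big).$$
Both groups have nonempty domain of discontinuity, so their Poincaré series converge at exponent 2. The squares of these diameters are therefore summable, and the graph has zero 2-dimensional measure.

By Theorem 7.1, $f$ is the restriction of an isometry $A$. Since $\partial C$ is dense in $\partial K$, it does not lie in a plane. Hence $A\gamma=\gamma'A$ for all $\gamma$, and $A$ descends to an isometry $M\to M'$. The geodesic homotopy in $C'$ joins it to the given homeomorphism, relative to the boundary. ∎

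## References

[AC] J.-P. Aubin, A. Cellina, *Differential Inclusions*, Springer, 1984.

[B+] T. Barbot et al., *Some open questions on anti-de Sitter geometry*, arXiv:1205.6103.

[Be] M. Belraouti, *Asymptotic behavior of Cauchy hypersurfaces in constant curvature space-times*, arXiv:1503.06343.

[BDMS] F. Bonsante, J. Danciger, S. Maloni, J.-M. Schlenker, *The induced metric on the boundary of the convex hull of a quasicircle in hyperbolic and anti de Sitter geometry*, arXiv:1902.04027.

[BS] F. Bonsante, A. Seppi, *Anti-de Sitter geometry and Teichmüller theory*, arXiv:2004.14414.

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[CS] Q. Chen, J.-M. Schlenker, *Convex surfaces with prescribed induced metrics in anti-de Sitter spacetimes*, arXiv:2405.01912.

[Di] B. Diallo, *Prescribing metrics on the boundary of convex cores of globally hyperbolic maximal compact AdS 3-manifolds*, arXiv:1303.7406. See also the appendix to the published version of [BDMS].

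[Do] A. Dold, *Lectures on Algebraic Topology*, Springer, 1972.

[DS] B. Dular, J.-M. Schlenker, *Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core*, arXiv:2612.00396.

[EM] D. Epstein, A. Marden, *Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces*, LMS Lecture Note Ser. 111, 1987.

[Fi] F. Fillastre, *Fuchsian polyhedra in Lorentzian space-forms*, arXiv:math/0702532.

[HS] Z.-X. He, O. Schramm, *Fixed points, Koebe uniformization and circle packings*, Ann. of Math. 137 (1993).

[La] H. Labeni, *Realizing metrics of curvature ≤ −1 on closed surfaces in Fuchsian anti-de Sitter manifolds*, arXiv:1912.03123.

[LS] F. Labourie, J.-M. Schlenker, *Surfaces convexes fuchsiennes dans les espaces lorentziens à courbure constante*, Math. Ann. 316 (2000).

[LLR] F. Luo, Y. Luo, Z. Rao, *A rigidity theorem for convex sets in hyperbolic 3-space*, arXiv:2602.23558.

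[Me] G. Mess, *Lorentz spacetimes of constant curvature*, Geom. Dedicata 126 (2007).

[Po] A. V. Pogorelov, *Extrinsic Geometry of Convex Surfaces*, AMS, 1973.

[P1] R. Prosanov, *Polyhedral surfaces in anti-de Sitter (2+1)-spacetimes*, arXiv:2510.09313.

[P2] R. Prosanov, *Rigidity of compact Fuchsian manifolds with convex boundary*, Int. Math. Res. Not. (2023).

[P3] R. Prosanov, *Hyperbolic 3-manifolds with boundary of polyhedral type*, preprint, 2022.

[PSS] R. Prosanov, J.-M. Schlenker, G. A. Smith, *On (2,1)-dimensional anti-de Sitter spacetimes with convex boundary*, arXiv:2610.05506.

[Sc] J.-M. Schlenker, *Hyperbolic manifolds with convex boundary*, Invent. Math. 163 (2006).

[Ta] A. Tamburelli, *Prescribing metrics on the boundary of anti-de Sitter 3-manifolds*, arXiv:1604.05186.
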